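\documentclass[a4paper,leqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\O{\mathcal O}
\def\d{\partial}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\DIV}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{hyp}{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[WKB analysis for focusing Schr\"odinger equations]{WKB analysis
for focusing nonlinear Schr\"odinger equations on the whole life-span of
the limit system}
\author{Claude}
\date{Autonomous unpublished manuscript}

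\begin{abstract}
The formal semi-classical limit of a focusing nonlinear Schr\"odinger
equation is an Euler system of elliptic type. This limit has been
justified for analytic data and small time, and for the integrable
equation. We prove that every smooth potential solution without vacuum of
the limit system is the limit of exact solutions, with a complete WKB
expansion in Sobolev spaces, for as long as it stays smooth. This holds in
any dimension, on compact manifolds and for a class of decaying densities
on $\R^n$, and uses neither analyticity nor integrability. The initial
data are corrected at higher order, which cannot be avoided in general. In
the absence of a scaling symmetry, the Planck constant has to avoid a set
whose density at the origin vanishes to infinite order.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be either $\R^n$ or a compact connected Riemannian manifold of
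dimension $n\ge 1$, without boundary. This paper concerns the behavior as
$\eps\to0$ of solutions to
\begin{equation}\label{eq:nls}
i\eps\d_t u^\eps+\frac{\eps^2}{2}\Delta u^\eps
=Vu^\eps-f\left(|u^\eps|^2\right)u^\eps,\qquad (t,x)\in[0,T]\times X,
\end{equation}
where $V=V(t,x)$ and $f$ are real-valued. The approximation
$u^\eps\approx\sqrt\rho\,e^{i\phi/\eps}$ leads to the Euler system for
potential flows,
\begin{equation}\label{eq:euler}
\left\{
\begin{aligned}
&\d_t\phi+\frac12|\nabla\phi|^2+V-f(\rho)=0,\\
&\d_t\rho+\DIV(\rho\nabla\phi)=0.
\end{aligned}
\right.
\end{equation}
In the defocusing case $f'<0$, this system is hyperbolic, and the
approximation holds as long as $(\rho,\phi)$ is smooth. This is a theorem
of E.~Grenier \cite{Grenier}; see \cite{AC1,ChironRousset} for more
general nonlinearities.

In the focusing case $f'>0$, which describes Kerr media and attractive
condensates, \eqref{eq:euler} is elliptic and its Cauchy problem is
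ill-posed \cite{Metivier,LNT}. For \eqref{eq:nls}, this corresponds to the
modulational instability, which amplifies some perturbations by a factor
$e^{ct/\eps}$. An approximate solution with an error $\O(\eps^\infty)$
therefore gives no control on the solution with the same initial data. Two
ways around this difficulty are known.
\begin{itemize}
\item For analytic data and coefficients, P.~G\'erard \cite{Gerard} and
L.~Thomann \cite{Thomann} construct approximate solutions with an error
$\O(e^{-\delta/\eps})$. This compensates for the instability during a
small time, which is not related to the life-span of $(\rho,\phi)$.
\item For the cubic equation on the line, inverse scattering describes the
limit up to the breaking time and beyond, either for special data or after
replacing the scattering data by an approximation; see \cite{KMM,TVZ}. For
non-analytic data, see the discussion in \cite{ClarkeMiller}.
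\end{itemize}
To our knowledge, the following question has remained open outside these
two situations. \emph{Given a smooth solution to \eqref{eq:euler} on
$[0,T]$, is there a family of solutions to \eqref{eq:nls} which follows it
on all of $[0,T]$?} We show that the answer is positive when there is no
vacuum.

\subsection{Focusing nonlinearities}

We denote by $C_b^\infty$ the space of smooth functions on $[0,T]\times X$
which are bounded, as well as all their derivatives.

\begin{hyp}
The time $T>0$ is arbitrary, and $V\in C^\infty_b$.
\begin{itemize}
\item The function $f$ is smooth on $]0,\infty[$, and $f'>0$ there. If
$X=\R^n$, then moreover $f$ is smooth on $[0,\infty[$ and has a zero of
finite order at the origin.
\item The pair $(\rho,\phi)$ is a smooth solution to \eqref{eq:euler} on
$[0,T]\times X$, with $\rho>0$. If $X=\R^n$, then moreover the first order
derivatives of $\phi$ and $\log\rho$ belong to $C_b^\infty$, and
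$|x|^k\rho$ is bounded for all $k\ge0$.
\end{itemize}
\end{hyp}

On $\R^n$, the typical density has exponential tails, like
$\operatorname{sech}^2x$. Set
\[
\ell=\frac12\log\rho,\qquad F(s)=f\left(e^{2s}\right).
\]
For real-valued $\ell^\eps$ and $\phi^\eps$, the function
$\exp(\ell^\eps+i\phi^\eps/\eps)$ solves \eqref{eq:nls} if and only if
\begin{equation}\label{eq:madelung}
\left\{
\begin{aligned}
&\d_t\phi^\eps+\frac12|\nabla\phi^\eps|^2+V-F(\ell^\eps)
-\frac{\eps^2}{2}\left(\Delta\ell^\eps+|\nabla\ell^\eps|^2\right)=0,\\
&\d_t\ell^\eps+\nabla\phi^\eps\cdot\nabla\ell^\eps
+\frac12\Delta\phi^\eps=0.
\end{aligned}
\right.
\end{equation}
A \emph{formal solution} is a sequence $(\ell_j,\phi_j)_{j\ge1}$ of
real-valued functions in $C_b^\infty$ such that $\ell+\sum\eps^{2j}\ell_j$
and $\phi+\sum\eps^{2j}\phi_j$ solve \eqref{eq:madelung} as formal power
series. We call a measurable set $\mathcal E\subset\,]0,1]$ \emph{thin} if
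the Lebesgue measure of $\mathcal E\cap\,]0,\eta]$ is $\O(\eta^m)$ as
$\eta\to0$, for every $m$.

\begin{theorem}\label{theo:main}
Under the above assumptions, the following holds.
\begin{enumerate}
\item There is a formal solution such that $\ell_{j\mid t=0}=0$ and
$\phi_{j\mid t=T}=0$ for all $j\ge1$.
\item For every formal solution, there are a thin set $\mathcal E$ and
solutions $u^\eps$ to \eqref{eq:nls} on $[0,T]$, for
$\eps\in\,]0,1]\setminus\mathcal E$, such that for all $s,J\in\N$, as
$\eps\to0$,
\begin{equation}\label{eq:wkb}
\sup_{t\in[0,T]}\bigg\|u^\eps e^{-i\phi/\eps}
-\sqrt\rho\,\exp\Big(\sum_{j=1}^J
\big(\eps^{2j}\ell_j+i\eps^{2j-1}\phi_j\big)\Big)\bigg\|_{H^s(X)}
=\O\left(\eps^{2J+1}\right).
\end{equation}
\item Suppose that $V=0$, and that either $X=\R^n$ or $f(y)=y^\sigma$ with
$\sigma>0$. Then \textup{(2)} holds for all sufficiently small $\eps$,
with no exceptional set.
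\end{enumerate}
\end{theorem}

In particular, we have in $L^\infty([0,T];H^s)$, for every $s$,
\begin{equation}\label{eq:lead}
\begin{gathered}
u^\eps e^{-i\phi/\eps}=\sqrt\rho+\O(\eps),\\
|u^\eps|^2=\rho+\O(\eps^2),\qquad
\eps\IM\left(\overline{u^\eps}\nabla u^\eps\right)
=\rho\nabla\phi+\O(\eps^2).
\end{gathered}
\end{equation}

\begin{remark}\label{rem:data}
The initial value of $u^\eps$ is part of the construction. With the formal
solution given by (1), the initial density is $\rho(0)+\O(\eps^\infty)$
and the initial phase is $\phi(0)+\O(\eps^2)$. If there is a formal
solution which vanishes at $t=0$, then by (2) it is enough to modify
$\sqrt{\rho(0)}e^{i\phi(0)/\eps}$ by $\O(\eps^\infty)$. We claim neither
uniqueness nor stability for $u^\eps$. We do not know whether the set
$\mathcal E$ is needed in the cases not covered by (3).
\end{remark}

The theorem would be false without a correction of the data.

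\begin{proposition}\label{prop:uncorrected}
Let $X=\T=\R/\Z$, $f(y)=y$ and $T>0$. There are $V$ and $(\rho,\phi)$
satisfying the assumptions, such that the solution to \eqref{eq:nls} with
initial value $\sqrt{\rho(0)}e^{i\phi(0)/\eps}$ satisfies
\[
\frac1\eps\left\|u^\eps e^{-i\phi/\eps}-\sqrt\rho
\right\|_{L^\infty([0,T];H^3)}\longrightarrow+\infty
\quad\text{as }\eps\to0.
\]
\end{proposition}

A single family of solutions can be used up to the breaking time.

\begin{corollary}\label{cor:life}
In the cases listed in Theorem~\ref{theo:main}~\textup{(3)}, let
$(\rho,\phi)$ satisfy the assumptions for every $T<T^*$, where
$0<T^*\le\infty$. There are $T^\eps\to T^*$ and solutions $u^\eps$ to
\eqref{eq:nls} on $[0,T^\eps]$ such that for all $s$,
\[
\sup_{t\in[0,T^\eps]}\left\|u^\eps e^{-i\phi/\eps}-\sqrt\rho
\right\|_{H^s}\longrightarrow0\quad\text{as }\eps\to0.
\]
\end{corollary}

On the circle, we infer that any density profile can be carried to any
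other one, in a prescribed time, with no external potential. Neither
profile has to be analytic.

\begin{corollary}\label{cor:plan}
Let $X=\T$, $V=0$ and $f(y)=y^\sigma$, $\sigma>0$. Let $T>0$, and let
$\rho_0,\rho_T\in C^\infty(\T)$ be positive, with the same integral. Then
\eqref{eq:euler} has a smooth solution with $\rho>0$, $\rho(0)=\rho_0$ and
$\rho(T)=\rho_T$. For all small $\eps$, there is a solution to
\eqref{eq:nls} satisfying \eqref{eq:lead}, with
\[
|u^\eps(0)|^2=\rho_0+\O(\eps^\infty),\qquad
|u^\eps(T)|^2=\rho_T+\O(\eps^2)\qquad\text{in every }H^s(\T).
\]
\end{corollary}

\subsection{Nonlinearities without a sign}

When $f'$ changes sign, as for competing cubic and quintic terms, a
solution to \eqref{eq:euler} may pass through both hyperbolic and elliptic
regions. We do not construct formal solutions in this case. The passage
from formal to exact solutions remains possible, for any $T$.

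\begin{theorem}\label{theo:mixed}
Let $X=\T^n$, $V\in C_b^\infty$, and let $f$ be real-analytic on
$]0,\infty[$, with no condition on the sign of $f'$. Let $(\rho,\phi)$
solve \eqref{eq:euler}, with $\rho>0$, and be real-analytic in a
neighborhood of $[0,T]\times\T^n$. Then statement \textup{(2)} of
Theorem~\ref{theo:main} holds.
\end{theorem}

\subsection{Structure of the paper}

In \S\ref{sec:approx}, we obtain the formal solution from boundary value
problems in time, of the kind used for mean field games
\cite{LasryLions}. The main step is in \S\ref{sec:linear}. There we give
up the Cauchy problem for the linearized operator $P^\eps$, and construct
a right inverse whose norm is polynomial in $1/\eps$. By duality, the only
obstacles are approximate solutions to $P^\eps z=0$ which are compactly
supported in time. We show that $-\d_\eps P^\eps$ is positive on such
functions, that those attached to different values of $\eps$ are almost
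orthogonal for this form, and that they all lie near a space of
polynomial dimension. They can therefore exist only for a few values of
$\eps$.

Avoiding resonant values of a small parameter by monotonicity is an idea
used by A.~Malchiodi and M.~Montenegro \cite{MM} for elliptic singular
perturbations; see also \cite{LSW} for resolvent bounds outside a small
set of frequencies. The derivation of solvability from an estimate on test
functions is classical \cite{Hormander}.

Theorem~\ref{theo:main} and Corollary~\ref{cor:life} are proved in
\S\ref{sec:semi}, Corollary~\ref{cor:plan} and
Proposition~\ref{prop:uncorrected} in \S\ref{sec:circle}, and
Theorem~\ref{theo:mixed} in \S\ref{sec:mixed}. The constants implied by
$\lesssim$ never depend on $\eps$.

\section{Construction of the approximate solution}\label{sec:approx}

\subsection{The correctors}

Denote
\[
D=\d_t+\nabla\phi\cdot\nabla,\qquad
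\mathcal A=\frac12\Delta+\nabla\ell\cdot\nabla
=\frac1{2\rho}\DIV(\rho\nabla\,\cdot\,),\qquad
W=F'(\ell)=2\rho f'(\rho).
\]
For the measure $\rho\,dx\,dt$, the operator $D$ is formally
skew-symmetric and $\mathcal A$ is formally symmetric. Our assumptions on
$f$ imply that
\begin{equation}\label{eq:F}
|F^{(k)}(s)|\le C_kF'(s),\qquad k\ge1,
\end{equation}
as long as $s$ stays within a bounded distance from the range of $\ell$.
This is clear if $X$ is compact. If $X=\R^n$ and $f$ vanishes to order
$\sigma$ at the origin, then $F^{(k)}(s)=\O(e^{2\sigma s})$ and
$F'(s)\ge ce^{2\sigma s}$ for $s$ bounded from above. Hence $W$ is
bounded, and the first order derivatives of $\log W$ are in $C_b^\infty$.

The terms of order $\eps^{2j}$ in \eqref{eq:madelung} give
\begin{equation}\label{eq:hier}
D\phi_j-W\ell_j=g_j,\qquad D\ell_j+\mathcal A\phi_j=h_j.
\end{equation}
Here $g_1=\frac12(\Delta\ell+|\nabla\ell|^2)$ and $h_1=0$. In general,
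$g_j$ and $h_j$ are determined by the previous correctors, and belong to
$C^\infty_b$ if these do. So the first point of Theorem~\ref{theo:main}
follows by induction from the next lemma.

\begin{lemma}\label{lem:hier}
For $g_j,h_j\in C_b^\infty$, the system \eqref{eq:hier} has a solution in
$C_b^\infty$ such that $\ell_{j\mid t=0}=0$ and $\phi_{j\mid t=T}=0$.
\end{lemma}

\begin{proof}
The derivatives of the flow of $\nabla\phi$ and of its inverse are
bounded, so transport equations associated to $D$ can be solved in
$C_b^\infty$. Subtracting from $\phi_j$ the solution to
$D\widetilde\phi=g_j$, $\widetilde\phi_{\mid t=T}=0$, we may suppose that
$g_j=0$. Write $\psi=\phi_j$ and $h=h_j$. Then $\ell_j=W^{-1}D\psi$, and
the problem is
\begin{equation}\label{eq:ell}
D\left(W^{-1}D\psi\right)+\mathcal A\psi=h,\qquad
D\psi_{\mid t=0}=0,\qquad\psi_{\mid t=T}=0.
\end{equation}
It is the variational problem associated to the form
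\[
\iint\Big(W^{-1}|D\psi|^2+\frac12|\nabla\psi|^2\Big)\rho\,dx\,dt,
\]
on the space of $H^1_{\rm loc}$ functions which vanish at $t=T$ and make
this form finite. Since $W$ is bounded, the form controls
$\iint\psi^2\rho$, by integration along the flow. As $\iint h^2\rho$ is
finite, the Lax--Milgram lemma provides a solution. The equation is
elliptic, and the condition at $t=0$ is the conormal one, so $\psi$ is
smooth on $[0,T]\times X$. This proves the lemma when $X$ is compact.

Let $X=\R^n$. In Lagrangian coordinates $(t,y)$, the measure $\rho\,dx$
becomes $\rho_0(y)dy$ with $\rho_0=\rho(0)$, and \eqref{eq:ell} becomes
\begin{equation}\label{eq:lag}
\d_t\left(W^{-1}\d_t\psi\right)
+\rho_0^{-1}\DIV_y\left(\rho_0G\nabla_y\psi\right)=h,\qquad
\d_t\psi_{\mid t=0}=0,\quad\psi_{\mid t=T}=0,
\end{equation}
where the matrix $G\in C_b^\infty$ is uniformly positive definite. Set
\[
E_k=\sup_{y_0\in\R^n}\sum_{|\gamma|\le k}\int_0^T\!\!\int_{|y-y_0|<1}
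\left(W^{-1}|\d_t\d_y^\gamma\psi|^2+|\nabla\d_y^\gamma\psi|^2\right)dy\,dt.
\]
Let $\omega=\exp(-\kappa\langle y-y_0\rangle)$, with
$\kappa=1+\|\nabla\log\rho_0\|_{L^\infty}$. Then $\omega^2/\rho_0$ and its
gradient are bounded, so $\omega^2\psi/\rho_0$ is an admissible test
function. We get, uniformly in $y_0$,
\[
\iint\omega^2\left(W^{-1}|\d_t\psi|^2+|\nabla\psi|^2\right)
\le C\iint\omega^2\left(\psi^2+1\right)<\infty.
\]
Now for each $y$,
\[
\int_0^T\psi^2dt\le T^2\sup_tW(t,y)\int_0^TW^{-1}|\d_t\psi|^2dt,
\]
and $W\to0$ as $|y|\to\infty$. The contribution of $\psi^2$ outside a
fixed ball is thus absorbed by the left hand side, and $E_0<\infty$.

Next, apply $\d_y^\gamma$ to \eqref{eq:lag}, with $|\gamma|=k\ge1$,
multiply by $\chi(y-y_0)^2\d_y^\gamma\psi$, where $\chi\in C_c^\infty$
equals one on the unit ball, and integrate by parts. The boundary terms at
$t=0$ and $t=T$ vanish. Since all the derivatives of $W^{-1}$ are
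$\O(W^{-1})$, Young's inequality yields $E_k\le C_k(E_{k-1}+1)$. Higher
time derivatives are estimated from \eqref{eq:lag} multiplied by $W$. By
Sobolev embedding, $\psi\in C_b^\infty$. Finally, $\ell_j$ vanishes at
$t=0$ and $D\ell_j=h-\mathcal A\psi$, so $\ell_j\in C_b^\infty$.
\end{proof}

\subsection{The equation for the remainder}

Fix any formal solution. By Borel's lemma, its two series are the Taylor
series at $\eps=0$ of real-valued functions
\[
\ell^\eps=\ell+\eps^2\widetilde\ell(\eps^2,t,x),\qquad
\phi^\eps=\phi+\eps^2\widetilde\phi(\eps^2,t,x),
\]
where $\widetilde\ell$ and $\widetilde\phi$ are smooth and bounded, with
bounded derivatives, on $[0,1]\times[0,T]\times X$. The left hand sides
$r_1^\eps$ and $r_2^\eps$ of the two equations in \eqref{eq:madelung} are
then $\O(\eps^\infty)$ in $C_b^\infty$. Set
\begin{gather*}
a^\eps=e^{\ell^\eps},\qquad W^\eps=F'(\ell^\eps),\qquad
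q^\eps=\Delta\ell^\eps+|\nabla\ell^\eps|^2,\\
B^\eps=\nabla\phi^\eps\cdot\nabla+\frac12\Delta\phi^\eps,\qquad
\mathcal T^\eps=\d_t+B^\eps.
\end{gather*}
The operator $B^\eps$ is skew-symmetric, with real coefficients. We have
$\mathcal T^\eps a^\eps=r_2^\eps a^\eps$ and $(\Delta-q^\eps)a^\eps=0$. As
in \cite{Grenier}, we keep a real phase and let the amplitude be complex:
the function $u^\eps=(a^\eps+\zeta)e^{i\phi^\eps/\eps}$ solves
\eqref{eq:nls} if and only if
\begin{equation}\label{eq:rem}
P^\eps\zeta=\frac1\eps\big(r_1^\eps(a^\eps+\zeta)-Q^\eps(\zeta)\big)
-ir_2^\eps a^\eps,
\end{equation}
where
\begin{align}
P^\eps\zeta&=i\mathcal T^\eps\zeta+\frac\eps2(\Delta-q^\eps)\zeta
+\frac1\eps W^\eps\RE\zeta,\label{eq:P}\\
Q^\eps(\zeta)&=\left(f(|a^\eps+\zeta|^2)-f((a^\eps)^2)\right)(a^\eps+\zeta)
-W^\eps\RE\zeta.\notag
\end{align}
The term $Q^\eps$ vanishes to second order at $\zeta=0$.

\section{The linearized operator}\label{sec:linear}

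All vector spaces are considered over $\R$. We write $\|\cdot\|_k$ for the
norm of $L^2(]0,T[;H^k(X))$, and
\[
\mathcal D=C_c^\infty(]0,T[\times X;\C),\qquad
(z,w)=\RE\int_Xz\overline w\,dx,\qquad
\langle z,w\rangle=\int_0^T(z,w)\,dt.
\]
The operator $P^\eps$ is symmetric on $\mathcal D$ for
$\langle\cdot,\cdot\rangle$. For $z\in\mathcal D$, we denote
$\alpha=\RE z$, $\theta=\IM z$ and $g=P^\eps z$.

\subsection{Energy estimates}

The following estimates involve $z$ on both sides. This is why they
contain no exponential in $1/\eps$.

\begin{lemma}\label{lem:energy}
For $\eps\in\,]0,1]$ and $z\in\mathcal D$,
\begin{align}
\|z\|_0^2&\lesssim\eps^{-2}\|W^\eps\alpha\|_0^2+\|g\|_{-1}\|z\|_1,
\label{eq:mass}\\
\eps\|z\|_1+\eps\|\d_tz\|_{-1}&\lesssim\|z\|_0+\|g\|_1.\label{eq:high}
\end{align}
If $X=\R^n$, then for all $R\ge1$,
\begin{equation}\label{eq:tail}
\int_0^T\!\!\int_{|x|\ge2R}|z|^2\lesssim
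\frac1{\eps R}\left(\|z\|_0+\|g\|_1\right)^2+\|g\|_0\|z\|_0.
\end{equation}
\end{lemma}

\begin{proof}
We have
\[
\frac12\frac d{dt}\|z\|_{L^2}^2=(\mathcal T^\eps z,z)
=\frac1\eps\int_XW^\eps\alpha\theta\,dx-(ig,z).
\]
Since $z(0)=0$, \eqref{eq:mass} follows from Young's inequality.

For \eqref{eq:high}, we use the quadratic part of the modulated energy of
\cite{LinZhang,AC2}, which is indefinite here. Let
$Hz=-\frac{\eps^2}2\Delta z-W^\eps\RE z$ and $e(t)=(Hz,z)$. The operator
$H$ is symmetric, and
\[
\mathcal T^\eps z=-\frac i\eps Hz-i\widetilde g,\qquad
\widetilde g=g+\frac\eps2q^\eps z.
\]
Because $(Hz,iHz)=0$, we find
\[
e'=\left([\mathcal T^\eps,H]z,z\right)-2(Hz,i\widetilde g),\qquad
[\mathcal T^\eps,H]=-\frac{\eps^2}2[B^\eps,\Delta]
-\left(\d_tW^\eps+\nabla\phi^\eps\cdot\nabla W^\eps\right)\RE.
\]
The operator $[B^\eps,\Delta]$ has order two, and its coefficients are
bounded in $C_b^\infty$. So
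\[
e'\lesssim\eps^2\|\nabla z\|_{L^2}^2+\|z\|_{L^2}^2+\|g\|_{H^1}^2,
\qquad\text{while}\qquad
\eps^2\|\nabla z\|_{L^2}^2\le2e+C\|z\|_{L^2}^2.
\]
Gronwall's lemma gives $e(t)\le C(\|z\|_0^2+\|g\|_1^2)$. Integrating the
last inequality in time, we obtain the bound for $\eps\|z\|_1$. The bound
for $\d_tz$ follows from \eqref{eq:P}.

Finally, let $\omega=\omega(x)\in[0,1]$ vanish for $|x|\le R$ and equal
one for $|x|\ge2R$, with $|\nabla\omega|\lesssim1/R$. On its support,
$W^\eps\lesssim1/R$. Hence
\[
\frac d{dt}\int\omega|z|^2\lesssim
\frac1{\eps R}\|z\|_{L^2}^2+\frac\eps R\|z\|_{L^2}\|\nabla z\|_{L^2}
+\|g\|_{L^2}\|z\|_{L^2},
\]
and \eqref{eq:tail} is a consequence of \eqref{eq:high}.
\end{proof}

\begin{corollary}\label{cor:dim}
For small $\eta>0$, there is a subspace $\mathcal F_\eta$ of
$L^2(]0,T[\times X)$, of dimension $\O(\eta^{-2n-2})$, with the following
property. If $\eps\in[\eta/2,\eta]$, $z\in\mathcal D$, $\|z\|_0=1$ and
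$\|P^\eps z\|_1\le\eta$, then the distance from $z$ to $\mathcal F_\eta$
is at most $1/2$.
\end{corollary}

\begin{proof}
Suppose that $X$ is compact. Divide $[0,T]$ into $L$ equal intervals. Let
$\mathcal F_\eta$ consist of the functions which are independent of $t$ on
each of them, with values in the sum of the eigenspaces of $-\Delta$ for
eigenvalues at most $\Lambda^2$, $\Lambda\ge1$. Its dimension is
$\O(L\Lambda^n)$. By Poincar\'e's inequality in time and \eqref{eq:high},
the distance from $z$ to $\mathcal F_\eta$ is at most
\[
\frac C\Lambda\|z\|_1+\frac{C\Lambda}L\|\d_tz\|_{-1}
\lesssim\frac1\eta\left(\frac1\Lambda+\frac\Lambda L\right).
\]
We take $\Lambda=A/\eta$ and $L=\lceil\Lambda^2\rceil$, with $A$ a large
constant.

If $X=\R^n$, let $R=A/\eta$, and multiply $z$ by a cut-off $\chi(x/R)$,
equal to one for $|x|\le2R$ and supported in $|x|\le3R$. By
\eqref{eq:tail}, the square of the error is $\O(A^{-1}+\eta)$. We then
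argue as above on a torus of side $10R$. The dimension is now
$\O(L(R\Lambda)^n)$.
\end{proof}

\subsection{Monotonicity with respect to $\eps$}

The term $i\d_t$ in $P^\eps$ does not depend on $\eps$. Therefore,
\begin{equation}\label{eq:der}
\|(\d_\eps^jP^\eps)z\|_{-1}\lesssim\eps^{-1-j}\|z\|_1,\qquad j=1,2.
\end{equation}
Introduce the symmetric bilinear form
$K^\eps(z,w)=-\langle(\d_\eps P^\eps)z,w\rangle$, and let
$\nabla^\eps z=\nabla z-z\nabla\ell^\eps$. An integration by parts gives
$\langle(q^\eps-\Delta)z,z\rangle=\|\nabla^\eps z\|_0^2$. Thus
\begin{equation}\label{eq:K}
K^\eps(z,z)=\frac12\|\nabla^\eps z\|_0^2
+\frac1{\eps^2}\iint W^\eps\alpha^2+\mathcal R^\eps(z),
\end{equation}
where
\[
\mathcal R^\eps(z)=2\langle(\d_\eps B^\eps)\theta,\alpha\rangle
+\frac\eps2\iint(\d_\eps q^\eps)|z|^2
-\frac1\eps\iint(\d_\eps W^\eps)\alpha^2.
\]
Since $\d_\eps\ell^\eps$ and $\d_\eps\phi^\eps$ are $\O(\eps)$ in
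$C_b^\infty$,
\begin{equation}\label{eq:R}
|\mathcal R^\eps(z)|\lesssim\eps\|\alpha\|_0\|\theta\|_1+\eps^2\|z\|_0^2
+\iint|F''(\ell^\eps)|\alpha^2.
\end{equation}
The dispersive term and the focusing term have opposite signs in the
energy $e$, but the same sign in \eqref{eq:K}.

\begin{lemma}\label{lem:mono}
There are $c,\eps_0>0$ such that for $\eps\le\eps_0$ and
$z\in\mathcal D$,
\[
\|P^\eps z\|_{-1}\le\eps^4\|z\|_1\quad\Longrightarrow\quad
K^\eps(z,z)\ge c\,\eps^2\|z\|_1^2.
\]
\end{lemma}

\begin{proof}
Let $S$ be the sum of the first two terms on the right hand side of
\eqref{eq:K}. Since $W^\eps$ is positive and bounded, \eqref{eq:mass}
yields $\|z\|_0^2\lesssim S+\eps^4\|z\|_1^2$. Since $\nabla\ell^\eps$ is
bounded, $\|z\|_1^2\lesssim S+\|z\|_0^2$. So $\|z\|_1^2\lesssim S$ for
small $\eps$. By \eqref{eq:R} and \eqref{eq:F},
$|\mathcal R^\eps(z)|\lesssim\eps S$. Hence
$K^\eps(z,z)\ge S/2\ge c\|z\|_1^2$.
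\end{proof}

We have kept the factor $\eps^2$ in the statement in view of
\S\ref{sec:mixed}. This lemma is the only place where the sign of $f'$
enters the proof of Theorem~\ref{theo:main}~(2).

\subsection{Resonant values of $\eps$}

For an integer $m\ge1$, let $\mu=2(m+4n+26)$, and consider the open subset
of $]0,1]$ defined by
\[
\mathcal E_m=\left\{\eps\ ;\ \text{there is }z\in\mathcal D
\text{ with }\|z\|_0=1\text{ and }\|P^\eps z\|_1<\eps^\mu\right\}.
\]

\begin{proposition}\label{prop:count}
For $\eta$ small enough, the measure of $\mathcal E_m\cap\,]0,\eta]$ is at
most $\eta^m$.
\end{proposition}

\begin{proof}
Set $\delta=\eta^\mu$, $p=2n+16$ and $M=\lceil\eta^{-2n-9}\rceil$. Note
that $\sqrt\delta\le\eta^p$. Let $I\subset[\eta/2,\eta]$ be an interval of
length at most $\eta^p$. We claim that for small $\eta$, the set
$\mathcal E_m\cap I$ does not contain $M$ points with mutual distances at
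least $\sqrt\delta$.

Suppose that $\eps_1,\dots,\eps_M$ are such points. Choose
$z_j\in\mathcal D$ with $\|z_j\|_0=1$ and $\|P^{\eps_j}z_j\|_1\le\delta$.
By \eqref{eq:high}, $\|z_j\|_1\lesssim\eta^{-1}$. For $j\ne k$, the
symmetry of the operators gives
\[
\left|\langle(P^{\eps_j}-P^{\eps_k})z_j,z_k\rangle\right|
=\left|\langle P^{\eps_j}z_j,z_k\rangle
-\langle z_j,P^{\eps_k}z_k\rangle\right|\le2\delta.
\]
By the mean value theorem, $|K^\eps(z_j,z_k)|\le2\sqrt\delta$ for some
$\eps\in I$, which depends on $j$ and $k$. Fix $\eps_*\in I$. From
\eqref{eq:der}, we infer
\[
|K^{\eps_*}(z_j,z_k)|\lesssim\eta^{p-5}\quad(j\ne k),\qquad
|K^{\eps_*}(z_j,z_j)|\lesssim\eta^{-4},\qquad
\|P^{\eps_*}z_j\|_{-1}\lesssim\eta^{p-3}.
\]
Let $z=\sum c_jz_j$, with $c_j\in\R$ and $\sum c_j^2=1$. For small $\eta$,
\[
K^{\eps_*}(z,z)\lesssim\eta^{-4}+M\eta^{p-5}\lesssim\eta^{-4},\qquad
\|P^{\eps_*}z\|_{-1}\le C\sqrt M\,\eta^{p-3}\le\eps_*^4.
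\]
So either $\|z\|_1\le1$, or Lemma~\ref{lem:mono} applies to $z$. In both
cases, $\|z\|_0^2\lesssim\eta^{-6}$. By duality, we have the Bessel
inequality
\[
\sum_{j=1}^M\langle z_j,w\rangle^2\lesssim\eta^{-6}\|w\|_0^2,\qquad
w\in L^2(]0,T[\times X).
\]
Sum this over an orthonormal basis of $\mathcal F_\eta$, and let $\Pi$ be
the orthogonal projection onto this space. Corollary~\ref{cor:dim} yields
\[
\frac34M\le\sum_{j=1}^M\|\Pi z_j\|_0^2
\lesssim\eta^{-6}\dim\mathcal F_\eta\lesssim\eta^{-2n-8}.
\]
For small $\eta$, this contradicts the choice of $M$. The claim is proved.

Consequently, $\mathcal E_m\cap I$ is covered by $M$ intervals of length
$2\sqrt\delta$. At most $\eta^{-p}$ intervals $I$ are needed to cover
$[\eta/2,\eta]$, so the measure of $\mathcal E_m\cap[\eta/2,\eta]$ is at
most $2M\eta^{-p}\sqrt\delta\le4\eta^{m+1}$. Summing over dyadic intervals
gives the result.
\end{proof}

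\subsection{A right inverse in Sobolev spaces}

\begin{proposition}\label{prop:inverse}
Let $m,k\ge1$ be integers, and $s=2k-1$. There is $\kappa>0$ such that for
all sufficiently small $\eps\notin\mathcal E_m$, there exists a linear
operator
\[
G^\eps:L^2(]0,T[;H^s)\to C([0,T];H^s),\qquad
P^\eps G^\eps=\mathrm{Id},\qquad\|G^\eps\|\le\eps^{-\kappa}.
\]
\end{proposition}

\begin{proof}
Multiplication by $e^{\pm i\phi^\eps/\eps}$ has norm $\O(\eps^{-|r|})$ on
$H^r$, $r\in\Z$. It is therefore enough to consider the symmetric operator
$\mathcal L=e^{i\phi^\eps/\eps}P^\eps e^{-i\phi^\eps/\eps}$, which has no
transport term:
\[
\mathcal L=i\d_t+\frac\eps2\Delta+\mathcal V,\qquad
\mathcal Vw=b_1w+b_2\overline w.
\]
The derivatives of order $r$ of $b_1$ and $b_2$ are $\O(\eps^{-1-r})$. For
small $\eps\notin\mathcal E_m$, the definition of $\mathcal E_m$ and
\eqref{eq:high} give
\[
\|z\|_1\le\eps^{-\mu-4}\|\mathcal Lz\|_1,\qquad z\in\mathcal D.
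\]
Given $g\in L^2H^{-1}$, the linear form
$\mathcal Lz\mapsto\langle g,z\rangle$ is thus well defined and bounded on
the subspace $\mathcal L\mathcal D$ of $L^2H^1$. Extend it by continuity,
and by zero on the orthogonal complement. It is represented by an element
$G_0g$ of $L^2H^{-1}$, and $\mathcal LG_0g=g$ in the sense of
distributions. The operator $G_0$ is linear on $L^2H^{-1}$, with norm at
most $\eps^{-\mu-4}$.

To reach $H^s$, let $\Lambda=(1-N^{-2}\Delta)^k$, with $N\ge1$. It
commutes with $i\d_t+\frac\eps2\Delta$ and with complex conjugation. The
commutator $[\Delta^j,\mathcal V]$ has order $2j-1$, so
\[
\|[\Lambda,\mathcal V]w\|_{H^{-1}}
\lesssim\eps^{-2k-3}\sum_{j=1}^kN^{-2j}\|w\|_{H^{2j-2}}
\lesssim\eps^{-2k-3}N^{-1}\|\Lambda w\|_{H^{-1}},
\]
uniformly in $N$, by the spectral theorem. Choose $N=\eps^{-\mu-2k-8}$.
Then the operator $Z=[\Lambda,\mathcal V]\Lambda^{-1}G_0$ has norm
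$\O(\eps)$ on $L^2H^{-1}$, and
$\Lambda\mathcal L\Lambda^{-1}G_0=\mathrm{Id}+Z$. For $g\in L^2H^s$, the
function
\[
w=\Lambda^{-1}G_0(\mathrm{Id}+Z)^{-1}\Lambda g
\]
solves $\mathcal Lw=g$, and
$\|w\|_s\lesssim N^{2k}\eps^{-\mu-4}\|g\|_s$.

Finally, $(i\d_t+\frac\eps2\Delta)w=g-\mathcal Vw$ belongs to $L^2H^s$,
and the free group is unitary on $H^s$. Hence $w\in C([0,T];H^s)$, with
\[
\sup_{t\in[0,T]}\|w(t)\|_{H^s}\lesssim\|w\|_s+\|g-\mathcal Vw\|_s.
\]
The right hand side is bounded by $\|g\|_s$ times a fixed power of
$1/\eps$.
\end{proof}

\section{Justification of the expansion}\label{sec:semi}

\subsection{Outside a thin set}

Fix $m\ge1$ and an odd integer $s>\max(m,n/2)$. Let $\kappa$ and $G^\eps$
be given by Proposition~\ref{prop:inverse}. We solve \eqref{eq:rem} by
finding a fixed point of
\[
\zeta\longmapsto G^\eps\Big(\frac1\eps\big(r_1^\eps(a^\eps+\zeta)
-Q^\eps(\zeta)\big)-ir_2^\eps a^\eps\Big).
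\]
The family $a^\eps$ is bounded in $C([0,T];H^s)$. If $X$ is compact, it is
also bounded away from zero, and if $X=\R^n$, then $f$ is smooth at the
origin. In both cases, for $\zeta$ and $\zeta'$ small in the algebra
$H^s$,
\[
\|Q^\eps(\zeta)-Q^\eps(\zeta')\|_{H^s}\lesssim
\left(\|\zeta\|_{H^s}+\|\zeta'\|_{H^s}\right)\|\zeta-\zeta'\|_{H^s}.
\]
Recall that $r_1^\eps$ and $r_2^\eps$ are $\O(\eps^\infty)$. For small
$\eps\notin\mathcal E_m$, the above map is therefore a contraction of the
ball of radius $\eps^{\kappa+m+2}$ in $C([0,T];H^s)$.

We have found $\eta_m>0$ with the following two properties. For
$\eta\le\eta_m$, the measure of $\mathcal E_m\cap\,]0,\eta]$ is at most
$\eta^m$. For $\eps\in\,]0,\eta_m]\setminus\mathcal E_m$, there is a
solution $u_m^\eps$ to \eqref{eq:nls} such that
\[
\sup_{t\in[0,T]}\left\|u_m^\eps e^{-i\phi^\eps/\eps}-a^\eps\right\|_{H^m}
\le\eps^m.
\]
We may suppose that $\eta_1\le1/2$ and that $\eta_m$ decreases to zero.
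Set
\[
\mathcal E=\,]\eta_1,1]\cup\bigcup_{m\ge1}
\left(\mathcal E_m\cap\,]\eta_{m+1},\eta_m]\right),\qquad
u^\eps=u_m^\eps\ \text{ for }\
\eps\in\,]\eta_{m+1},\eta_m]\setminus\mathcal E.
\]
For $\eta\le\eta_m$, the measure of $\mathcal E\cap\,]0,\eta]$ is at most
$\sum_{j\ge m}\eta^j\le2\eta^m$, so $\mathcal E$ is thin. With
$U^\eps=a^\eps e^{i\phi^\eps/\eps}$, we have
\begin{equation}\label{eq:close}
\|u^\eps-U^\eps\|_{L^\infty([0,T];H^s)}=\O(\eps^\infty)
\qquad\text{for every }s,
\end{equation}
as $\eps\to0$ outside $\mathcal E$. Taylor's formula for $\ell^\eps$ and
$\phi^\eps$ turns \eqref{eq:close} into \eqref{eq:wkb}. This proves the
second point of Theorem~\ref{theo:main}.

\subsection{Removing the exceptional set}

Let $V=0$. Since $\mathcal E$ is thin, for every small $\eps$ we can find
$\eps_-\le\eps\le\eps_+$, with $\eps_\pm\notin\mathcal E$ and
$\eps_\pm-\eps=\O(\eps^\infty)$. Define
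\begin{align*}
\widetilde u^\eps(t,x)&=u^{\eps_-}(\lambda t,\lambda x),
&\lambda&=\eps_-/\eps,&&\text{if }X=\R^n,\\
\widetilde u^\eps(t,x)&=\lambda^{1/\sigma}u^{\eps_+}(\lambda t,x),
&\lambda&=\eps/\eps_+,&&\text{if $X$ is compact and }f(y)=y^\sigma.
\end{align*}
In both cases $\lambda\le1$, and $\widetilde u^\eps$ solves \eqref{eq:nls}
on $[0,T]$ with the parameter $\eps$. The $H^s$ norms of $U^\eps$,
$\d_\eps U^\eps$ and $\d_tU^\eps$ are bounded by powers of $1/\eps$. On
$\R^n$, this uses the rapid decay of $\rho$, which gives the same bound
for $x\cdot\nabla U^\eps$. Since $\lambda=1+\O(\eps^\infty)$, the family
$\widetilde u^\eps$ still satisfies \eqref{eq:close}. This completes the
proof of Theorem~\ref{theo:main}.

\begin{proof}[Proof of Corollary~\ref{cor:life}]
Let $T_k$ increase to $T^*$. By \eqref{eq:wkb} with $J=0$, there is
$\eta_k>0$ such that for all $\eps\le\eta_k$, some solution on $[0,T_k]$
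satisfies $\|u^\eps e^{-i\phi/\eps}-\sqrt\rho\|_{H^k}\le1/k$ there. Take
$\eta_k$ decreasing to zero, and use this solution, with $T^\eps=T_k$,
when $\eta_{k+1}<\eps\le\eta_k$.
\end{proof}

\section{Examples on the circle}\label{sec:circle}

\subsection{Prescribed initial and final densities}

To prove Corollary~\ref{cor:plan}, we only have to construct
$(\rho,\phi)$. This is the planning problem of P.-L.~Lions, for which
classical solutions in one dimension are obtained in \cite{MSM}. We give a
short argument in our case.

Let $\mathsf m=\int_\T\rho_0$. Let $Y_0$ and $Y_T$ be the inverses of the
maps $x\mapsto\int_0^x\rho_0$ and $x\mapsto\int_0^x\rho_T$ from $\R$ to
$\R$. Their derivatives take values in some compact interval
$I\subset\,]0,\infty[$. Choose $\Phi\in C^\infty(\R)$ such that
$\Phi''(s)=s^{-3}f'(1/s)$ on $I$, with $\Phi''$ positive everywhere and
constant outside a compact set. We minimize
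\[
\int_0^T\!\!\int_0^{\mathsf m}
\Big(\frac12(\d_tY)^2+\Phi(\d_\xi Y)\Big)d\xi\,dt
\]
over the pairs $(Y,c)\in H^1_{\rm loc}\times\R$ such that
\[
Y(t,\xi+\mathsf m)=Y(t,\xi)+1,\qquad Y(0,\xi)=Y_0(\xi),\qquad
Y(T,\xi)=Y_T(\xi+c).
\]
A bound on the functional gives a bound on $c$ and on $Y$ in $H^1$ of a
period, so a minimizer exists. It solves the uniformly elliptic equation
\[
\d_t^2Y+\d_\xi\left(\Phi'(\d_\xi Y)\right)=0,
\]
with smooth Dirichlet data. By the regularity theory for uniformly convex
integrands \cite{LU}, $Y$ is smooth up to the boundary. The function
$\d_\xi Y$ is periodic and solves a linear elliptic equation in divergence
form. By the maximum principle, it takes its values in $I$.

Define $\rho$ and $v$ by $\rho(t,Y)=1/\d_\xi Y$ and $v(t,Y)=\d_tY$. Then
\[
\d_t\rho+\d_x(\rho v)=0,\qquad\d_tv+v\d_xv=\d_xf(\rho),
\]
and $\rho$ has the required values at $t=0$ and $t=T$. For $\tau\in\R$,
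the pair $(Y(t,\xi+\tau t),c+\tau T)$ is admissible. Differentiating the
functional at $\tau=0$, we get $\iint\d_tY\d_\xi Y=0$, that is,
$\int_0^T\int_\T v\,dx\,dt=0$. Since $\int_\T v\,dx$ is conserved, it
vanishes, and $v=\d_x\phi$ with $\phi$ periodic. After adding a function
of time to $\phi$, we obtain a solution to \eqref{eq:euler}.
Corollary~\ref{cor:plan} now follows from Theorem~\ref{theo:main}.

\subsection{Uncorrected initial data}

We prove Proposition~\ref{prop:uncorrected}. Let
\[
\mathcal K=[T/3,2T/3]\times[-1/8,1/8].
\]
Let $\beta\ge0$ be smooth, nonzero, even in $x$ and supported in
$\mathcal K$. For small $\delta>0$, set
\[
\rho=1+\delta\d_x^2\beta,\qquad
\phi=-\delta\int_{-1/2}^x\frac{\d_t\d_x\beta}{\rho}\,dx',\qquad
V=\rho-\d_t\phi-\frac12(\d_x\phi)^2.
\]
By parity, $\phi$ is supported in $\mathcal K$. The pair $(\rho,\phi)$
solves \eqref{eq:euler}, and the solution $u^\eps$ in the statement equals
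$1$ for $t\le T/3$.

Suppose that the conclusion fails. Along a sequence $\eps\to0$, we can
then write
\[
u^\eps=\exp\left(\ell+\eps\lambda^\eps+i\phi/\eps+i\eps\psi^\eps\right),
\]
where the real-valued functions $\lambda^\eps$ and $\psi^\eps$ are bounded
in $L^\infty([0,T];H^3)$ and vanish for $t\le T/3$. The system
\eqref{eq:madelung} reads
\[
D\psi^\eps-\frac{F(\ell+\eps\lambda^\eps)-F(\ell)}{\eps^2}=g_1+\O(\eps),
\qquad
\left(D+\eps^2\d_x\psi^\eps\d_x\right)\lambda^\eps
=-\eps\mathcal A\psi^\eps.
\]
By the second equation, $\lambda^\eps/\eps$ is bounded in $L^\infty$. A
weak limit $(\ell_1,\phi_1)$ of $(\lambda^\eps/\eps,\psi^\eps)$ solves
\eqref{eq:hier} with $j=1$, and vanishes for $t<T/3$. Outside
$\mathcal K$, this system says that $\phi_1$ is harmonic in $(t,x)$ and
$2\ell_1=\d_t\phi_1$. The complement of $\mathcal K$ in $]0,T[\times\T$ is
connected, so $(\ell_1,\phi_1)$ is supported in $\mathcal K$.

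Let $\vartheta$ solve $D(W^{-1}D\vartheta)+\mathcal A\vartheta=0$, with
the same values as $e^{2\pi t}\cos(2\pi x)$ at $t=0$ and $t=T$, and let
$\alpha=W^{-1}D\vartheta$. Integrating by parts, we find
\[
\iint\rho\,g_1\alpha=\iint\rho\,(D\phi_1-W\ell_1)\alpha
=\iint\rho\,\vartheta\,(\mathcal A\phi_1+D\ell_1)=0.
\]
On the other hand, as $\delta\to0$, elliptic estimates show that $\alpha$
converges uniformly to $\pi e^{2\pi t}\cos(2\pi x)$, while
$g_1=\frac\delta4\d_x^4\beta+\O(\delta^2)$. Hence
\[
\frac1\delta\iint\rho\,g_1\alpha\longrightarrow
4\pi^5\iint\beta\,e^{2\pi t}\cos(2\pi x)>0.
\]
This is a contradiction if $\delta$ has been chosen small enough.

\section{Nonlinearities without a sign}\label{sec:mixed}

To prove Theorem~\ref{theo:mixed}, it suffices to establish
Lemma~\ref{lem:mono} under its assumptions. Consider any sequence
$\eps\to0$, and nonzero functions $z=\alpha+i\theta\in\mathcal D$,
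depending on $\eps$, such that $g=P^\eps z$ satisfies
$\|g\|_{-1}\le\eps^4\|z\|_1$. Set $\vartheta=\eps\theta$, and normalize
\[
\|\alpha\|_1^2+\|\vartheta\|_1^2=1.
\]
Then $\eps\|z\|_1\le1$ and $\|g\|_{-1}\le\eps^3$. We shall prove that
$K^\eps(z,z)\to1$, which implies the lemma.

The equation $P^\eps z=g$ is equivalent to
\[
\mathcal T^\eps\alpha+\frac12(\Delta-q^\eps)\vartheta=\IM g,\qquad
-\mathcal T^\eps\vartheta+\frac{\eps^2}2(\Delta-q^\eps)\alpha
+W^\eps\alpha=\eps\RE g.
\]
So $\d_t\alpha$ and $\d_t\vartheta$ are bounded in $L^2H^{-1}$. By the
Aubin--Lions lemma, the sequence $(\alpha,\vartheta)$ is relatively
compact in $L^2$. Any limit point $(\alpha_0,\vartheta_0)$, extended by
zero for $t<0$, solves
\[
\mathcal T^0\alpha_0+\frac12(\Delta-q^0)\vartheta_0=0,\qquad
\mathcal T^0\vartheta_0=W\alpha_0.
\]
Differentiating the second equation in $x$, we see that
$\mathbf y=(\alpha_0,\vartheta_0,\nabla\vartheta_0)$ solves a first order
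system $\d_t\mathbf y=\sum A_j\d_j\mathbf y+A_0\mathbf y$ with analytic
coefficients. The hypersurfaces $\{t=\text{const}\}$ are compact and
non-characteristic. Holmgren's theorem for distribution solutions
\cite[\S21]{Treves} shows that $\mathbf y=0$. Therefore,
\[
\|\alpha\|_0+\|\vartheta\|_0\longrightarrow0,
\]
and $\mathcal R^\eps(z)\to0$ by \eqref{eq:R}.

Since $\mathcal T^\eps$ is real and skew-symmetric,
$\langle i\mathcal T^\eps z,\overline z\rangle=0$. Pairing the equation
with $\overline z/\eps$, we obtain
\begin{equation}\label{eq:equi}
\frac12\|\nabla^\eps\theta\|_0^2+\frac1{\eps^2}\iint W^\eps\alpha^2
=\frac12\|\nabla^\eps\alpha\|_0^2+\O(\eps).
\end{equation}
Multiplying \eqref{eq:equi} by $\eps^2$ shows that
$\|\vartheta\|_1\to0$. By the normalization,
$\|\nabla^\eps\alpha\|_0\to1$. Finally, we insert \eqref{eq:equi} into
\eqref{eq:K}, which eliminates $W^\eps$:
\[
K^\eps(z,z)=\|\nabla^\eps\alpha\|_0^2+\mathcal R^\eps(z)+\O(\eps)
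\longrightarrow1.
\]
This proves Theorem~\ref{theo:mixed}.

\end{document}
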